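\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\PP{\mathbf{P}}
\def\cB{\mathcal{B}}
\def\cM{\mathcal{M}}
\def\cG{\mathcal{G}}
\def\eps{\varepsilon}
\def\dH{\dim_{\mathcal{H}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tan}{\operatorname{Tan}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}

\title{On the Hausdorff dimension that guarantees every angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A set $E\subset\R^d$ contains the angle $\alpha$ if some three of its points form this angle. We prove that when $d$ is even, every Borel set $E\subset\R^d$ with
$$\dH E>\frac d2$$
contains every angle $\alpha\in(0,\pi)$. This improves the bound $d-1$ of Harangi, Keleti, Kiss, Maga, M\'ath\'e, Mattila and Strenner, and by an example of M\'ath\'e the threshold $d/2$ is optimal. Following Liu's work on radial projections, we call a pair of points good or bad according to the mass of the tube through them. After a suitable blow-up the bad directions lie in countably many subspaces of dimension $d/2$, and a random rotation produces the angle $\alpha$ from good pairs alone.
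\end{abstract}
\maketitle

\section{Introduction}

We say $E\subset\R^d$ \emph{contains the angle} $\alpha\in[0,\pi]$ if there are distinct $x,y,z\in E$ such that $y-x$ and $z-x$ make the angle $\alpha$. In terms of the radial projection
$$\pi^x(y)=\frac{y-x}{|y-x|},$$
this reads $\pi^x(y)\cdot\pi^x(z)=\cos\alpha$. Let $C(d,\alpha)$ be the supremum of $\dH E$ over Borel sets $E\subset\R^d$ that do not contain the angle $\alpha$.

The problem of finding $C(d,\alpha)$ was raised by Keleti. Using the Marstrand--Mattila slicing theorem, Harangi, Keleti, Kiss, Maga, M\'ath\'e, Mattila and Strenner \cite[Theorems 2.2, 2.4]{HK} proved
\begin{equation}\label{old}
C(d,\alpha)\leq d-1\ \text{ for all }\alpha,\qquad C(d,\pi/2)\leq\lceil d/2\rceil .
\end{equation}
The sphere shows that the first bound is sharp for $\alpha=0,\pi$. From the other side, M\'ath\'e \cite{Mathe} showed
\begin{equation}\label{lower}
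C(d,\alpha)\geq d/8\ \text{ for all }\alpha,\qquad C(d,\pi/2)\geq d/2 .
\end{equation}
See \cite{Har,Fra} for other constructions. So the dimension that guarantees every angle in $(0,\pi)$ lies between $d/2$ and $d-1$. As far as we know, the bound $d-1$ has not been improved in the literature.

More is known if the angle is not prescribed exactly. The set of angles of $E$ has positive measure if $\dH E>\frac{d+1}2$ \cite{IMP}, and this threshold is lowered to $\frac d2$ in \cite{IP}. It is $\delta$-dense if $\dH E>c_\delta d$ for a certain $c_\delta<1$ \cite{Mathe}. Neither conclusion produces a given angle. We prove the following.

\begin{thm}\label{main}
Let $d\geq2$ be even and let $E\subset\R^d$ be a Borel set with $\dH E>d/2$. Then $E$ contains every angle $\alpha\in(0,\pi)$.
\end{thm}

Together with \eqref{lower}, this gives
$$\max_{0<\alpha<\pi}C(d,\alpha)=\frac d2\qquad(d\text{ even}).$$
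Thus in even dimensions no non-degenerate angle is easier to avoid than the right angle. We do not determine the individual values $C(d,\alpha)$, $\alpha\neq\pi/2$. For odd $d$ the inclusion $\R^d\subset\R^{d+1}$ leaves a gap of $\frac12$, which we expect can be closed.

\begin{conj}\label{conj}
Theorem \ref{main} also holds for odd $d\geq 3$.
\end{conj}

\subsection{Angles and radial projections}
Our starting point is the argument of Liu \cite{Liu}, itself inspired by \cite{GIOW}. A pair $(x,y)$ is good if the tubes around the line through $x,y$ are light. Good pairs give $L^2$ estimates for radial projections, and bad pairs have small total mass. In our setting the $L^2$ estimate says that angles formed by good pairs have a continuous density. We need this density to be positive at one given value. For that the small mass of the bad pairs is not enough, since they might account for all angles close to $\alpha$. We therefore determine where the bad pairs are.

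In Section \ref{sec:blowup} we let $y-x$ and $z-x$ have very different lengths. This replaces the common vertex by two independent pairs of points, taken from two tangent measures. A far point and a close pair were used for approximate right angles in \cite{HK}, and related blow-ups give lower bounds for incidences in \cite{DGO,CPZ}. Here we rely on Ren's extension \cite{Ren} of the radial projection theorem of Orponen, Shmerkin and Wang \cite{OSW}.

In Section \ref{sec:bad} we choose the tangent measures from a CP-chain \cite{Fur,HS}. Whether a tube is light is then governed by its direction, and we show that the bad directions lie in countably many subspaces. This step adapts to $\R^d$ Wu's theorem \cite{Wu} that planar CP-chains have countably many exceptional projections, and it rests on Hochman's work on entropy growth \cite{Hoc}. For related projection theorems see \cite{Orp,CSWZ}.

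In Section \ref{sec:proof} we take a random rotation that turns every vector by $\alpha$, and find many solutions outside these subspaces.

\vskip.125in
{\bf Notation.} By \eqref{old} we may fix $d=2m\geq4$ and $\alpha\in(0,\pi)\setminus\{\pi/2\}$. We write $a\lesssim b$ for $a\leq Cb$, and $\|\nu\|$ for the mass of $\nu$. For a subspace $V$, $\Pi_V$ and $P_V$ are the orthogonal projections onto $V$ and $V^\perp$, and a vector in place of $V$ stands for its span. We write $P_V\nu$ for the image of $\nu$. Planes are affine. $Q_n(x)$ is the dyadic cube of side $2^{-n}$ containing $x$. Logarithms have base $2$, and measures converge weakly.

\section{Preliminaries}

\subsection{Frostman measures and angles}
A measure $\nu$ is \emph{$(\sigma,K)$-Frostman} if $\nu(B(x,r))\leq Kr^\sigma$ for all open balls. On a fixed compact set such measures form a compact metrizable space. If $\sigma>0$, the \emph{direction measure}
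$$\theta_\lambda=\int\pi^x_*\lambda\,d\lambda(x)$$
depends continuously on $\lambda$ in such a space, because $\lambda\times\lambda$ vanishes on the diagonal.

For measures $\nu,\nu'$ on $S^{d-1}$ put
$$\cB(\nu,\nu')=\lim_{\delta\to0}\frac1{2\delta}\,\nu\times\nu'\{(e,e'):|e\cdot e'-\cos\alpha|\leq\delta\}$$
when the limit exists. If $\cB(\nu,\nu')>0$, then some $e\in\supp\nu$ and $e'\in\supp\nu'$ make the angle $\alpha$. The next lemma is the spherical form of the Mattila--Sj\"olin theorem \cite{MS}.

\begin{lem}\label{MS}
Let $\sigma,\sigma'\leq d-1$ and $\sigma+\sigma'>d$. On the set of pairs where $\nu$ is $(\sigma,K)$-Frostman and $\nu'$ is $(\sigma',K)$-Frostman, the limit $\cB(\nu,\nu')$ exists uniformly and is continuous in $(\nu,\nu')$.
\end{lem}
\begin{proof}
Let $\nu_k$ be the projection of $\nu$ to spherical harmonics of degree $k$, and $C_k$ the corresponding Gegenbauer polynomial with $C_k(1)=1$. By the Funk--Hecke formula, the image of $\nu\times\nu'$ under $e\cdot e'$ is, as a distribution on $(-1,1)$,
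\begin{equation}\label{series}
c_d(1-a^2)^{\frac{d-3}2}\sum_k\langle\nu_k,\nu'_k\rangle\, C_k(a).
\end{equation}
Comparison with the Poisson kernel at radius $1-1/R$ gives, for $R\geq 2$,
$$\sum_{k\leq R}\|\nu_k\|_2^2\lesssim\iint\frac{R^{-1}\,d\nu(e)\,d\nu(e')}{(R^{-1}+|e-e'|)^d}\lesssim_K R^{d-1-\sigma}.$$
Also $|C_k(a)|\lesssim k^{-(d-2)/2}$ locally uniformly in $(-1,1)$, see \cite[Chapter VII]{Sze}. So the terms with $R/2<k\leq R$ contribute $O(R^{(d-\sigma-\sigma')/2})$. Hence \eqref{series} converges uniformly in $\nu,\nu'$ and in $a$ near $\cos\alpha$, and each term is continuous.
\end{proof}

In particular $\cB$ commutes with averages within these classes. We say that two finite measures $\theta,\theta'$ on $S^{d-1}$ \emph{miss $\alpha$} if for every $\eps>0$ there are $\theta_\eps\leq\theta$ and $\theta'_\eps\leq\theta'$ with
$$\|\theta-\theta_\eps\|\leq\eps,\qquad\|\theta'-\theta'_\eps\|\leq\eps,\qquad\cB(\theta_\eps,\theta'_\eps)=0.$$

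\begin{lem}\label{miss}
If $\theta,\theta'$ miss $\alpha$, and $\nu\ll\theta$, $\nu'\ll\theta'$ are as in Lemma \ref{MS}, then $\cB(\nu,\nu')=0$.
\end{lem}
\begin{proof}
Take $\eps=N^{-2}$. By monotonicity $\cB$ vanishes on the pair $\min(\nu,N\theta_\eps)$, $\min(\nu',N\theta'_\eps)$. These measures stay in the Frostman classes of $\nu,\nu'$ and tend to $\nu,\nu'$ as $N\to\infty$.
\end{proof}

\subsection{Entropy}
For a random vector $Z$ with law $\nu$, write $Z_n=Q_n(Z)$ and $H_n(\nu)=H(Z_n)$, the Shannon entropy. Translations, bi-Lipschitz maps and perturbations of $Z$ of size $O(2^{-n})$ change it by $O(1)$. The \emph{component} $\nu^{(j)}$ is the random measure obtained by conditioning $\nu$ on $Z_j$ and rescaling this cube to the unit cube. If $\kappa$ is a measure on $\R$, $\kappa_w$ is its image under $r\mapsto rw$.

We use two known results. The first is the Kaimanovich--Vershik inequality \cite{KV}, applied after discretization as in \cite[Section 4]{Hoc}:
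\begin{equation}\label{KV}
H_q(\rho*\nu^{*N})-H_q(\rho)\leq N\big(H_q(\rho*\nu)-H_q(\rho)\big)+O(N).
\end{equation}
The second is Hochman's theorem on repeated convolutions \cite[Theorem 4.6]{Hoc}, in the following weak form.

\begin{thm}\label{Hochman}
Given $b,\eps>0$ and a large integer $l$, there is $N$ such that the following holds for all large $q$. If $\kappa$ is a probability measure on $[0,1)$ with $H_q(\kappa)\geq bq$, then $\E H_l((\kappa^{*N})^{(j)})\geq(1-\eps)l$ for at least $bq/2$ values of $j<q$.
\end{thm}

\begin{lem}\label{growth}
Let $b,c\in(0,1]$ and $\eps=b^2c/64$. For every large $l$ there is $\eta>0$ such that the following holds for all large $q$. Let $(\rho,\kappa)$ be a random pair of probability measures on $[0,1)^{d-1}$ and $[0,1)$, and let $w\in\R^{d-1}$, $1\leq|w|\leq2$. If $\E H_q(\kappa)\geq bq$ and
\begin{equation}\label{unsat}
\frac1q\sum_{j<q}\E\big(H_l(\rho^{(j)})-H_l(P_w\rho^{(j)})-(1-c)l\big)_+\leq\eps l,
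\end{equation}
then $\E H_q(\rho*\kappa_w)\geq\E H_q(\rho)+\eta q$.
\end{lem}
\begin{proof}
Apply Theorem \ref{Hochman} with $b/2$ and $c/2$, and put $\zeta=\kappa^{*N}$. Since $H_q(\kappa)\geq bq/2$ with probability at least $b/2$,
$$\frac1q\sum_{j<q}\E\big(H_l(\zeta^{(j)})-(1-c)l\big)_+\geq\frac b2\cdot\frac b4\cdot\frac{cl}2=4\eps l.$$
For any two components,
$$H_l\big(\rho^{(j)}*(\zeta^{(j)})_w\big)\geq\max\big\{H_l(\rho^{(j)}),\ H_l(P_w\rho^{(j)})+H_l(\zeta^{(j)})\big\}-O(1).$$
For the second bound, first reveal the image of the sum under $P_w$, and then condition on the first summand. Next, $H_q=\frac1l\sum_{j<q}(H_{j+l}-H_j)+O(l+\log N)$ for the measures at hand. In the $j$-th term for $\rho*\zeta_w$ we condition on the level $j$ cubes of both summands. With \eqref{unsat} this gives
$$\E H_q(\rho*\zeta_w)-\E H_q(\rho)\geq3\eps q-O(q/l+l+\log N)\geq\eps q$$
for large $l$ and then large $q$. By \eqref{KV} we can take $\eta=\eps/(2N)$.
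\end{proof}

\section{From angles in $E$ to angles between tangent measures}\label{sec:blowup}

Suppose from now on that $\dH E>m$ and that $E$ does not contain the angle $\alpha$. After a similarity, there is a $(t_1,C)$-Frostman probability measure $\mu$ with compact support $F\subset E\cap[0,1)^d$, where $m<t_1<m+1$. By the first bound in \eqref{old}, applied in $\R^{m+1}$, $\mu$ vanishes on every $(m+1)$-plane.

Fix $t_0\in(m,t_1)$. For a dyadic cube $Q$ of side $2^{-n}$ with $\mu(Q)>0$, let $\mu^Q$ be $\mu|_Q/\mu(Q)$ rescaled to the unit cube. Let $\lambda_Q\leq\mu^Q$ be the part coming from those $x\in Q$ for which
\begin{equation}\label{pliss}
\mu(Q_{n+k}(x))\leq2^{-t_0k}\mu(Q_n(x))\quad\text{for all }k\geq0.
\end{equation}
For a suitable $C_0$, the measure $\mu$ and all $\lambda_Q$ belong to the space $\cM$ of $(t_0,C_0)$-Frostman measures of mass at most $1$ on $[0,1]^d$. Let $\Tan(x)\subset\cM$ be the set of limit points of $\lambda_{Q_n(x)}$. The aim of this section is the following.

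\begin{prop}\label{tangent}
For $\mu$-a.e.\ $x_0$:
\begin{enumerate}
\item[(a)] every $\lambda\in\Tan(x_0)$ vanishes on all $(m+1)$-planes;
\item[(b)] $\theta_\lambda,\theta_{\lambda'}$ miss $\alpha$ for all $\lambda,\lambda'\in\Tan(x_0)$.
\end{enumerate}
\end{prop}

\subsection{Good and bad pairs}
For a Borel set $G$ of pairs write $G^x=\{y:(x,y)\in G\}$. We call $G$ \emph{$(\sigma,K,\eps)$-good} for $\lambda\in\cM$ if $\lambda\times\lambda(G^c)\leq\eps$, $|x-y|\geq1/K$ on $G$, and every $\pi^x_*(\lambda|_{G^x})$ is $(\sigma,K)$-Frostman.

We need the case of \cite[Theorem 1.13]{Ren} in which there are no concentrated plates.

\begin{thm}[Ren]\label{Ren}
Let $m<\sigma<t_0$. There are $N,K_0,\eta>0$ with the following property. Let $\lambda_1,\lambda_2\in\cM$ have supports at distance at least $c_0$, and let $K\geq K_0$, $r_0\leq1$. Assume the $r_0$-neighborhood of every $(m+1)$-plane has $(\lambda_1+\lambda_2)$-measure less than $1/K$. Then there is a set $Bad$ with $\lambda_1\times\lambda_2(Bad)\lesssim K^{-\eta}$ such that
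$$\lambda_2(T\setminus Bad^x)\lesssim(K/r_0)^Nr^\sigma$$
for all $x\in\supp\lambda_1$ and all $r$-tubes $T$ through $x$. The implicit constants depend only on $d,\sigma,t_0,C_0,c_0$.
\end{thm}

\begin{lem}\label{good}
Let $\eps>0$.
\begin{enumerate}
\item[(a)] If $0<\sigma<m$, there is $K$ such that every $\lambda\in\cM$ has a $(\sigma,K,\eps)$-good set.
\item[(b)] If $m<\sigma<t_0$ and $\lambda_n\to\lambda$ in $\cM$, where $\lambda$ vanishes on all $(m+1)$-planes, there is $K$ such that $\lambda_n$ has a $(\sigma,K,\eps)$-good set for all large $n$.
\end{enumerate}
\end{lem}
\begin{proof}
In both parts we first discard the pairs with $|x-y|<2c_0$. For small $c_0$ they have mass at most $\eps/2$.

(a) Let $T^\delta_{x,y}$ be the $\delta$-neighborhood of the line through $x,y$. As in \cite{Liu}, put
$$Bad_\delta=\{(x,y):|x-y|\geq 2c_0,\ \lambda(T^\delta_{x,y})\geq\delta^\sigma\}.$$
Let $V$ be a random $m$-dimensional subspace, and $f_V$ the density of $\Pi_V\lambda$. Define $R$ by $R^m=\delta^{(\sigma-m)/2}$, and let $g_V$ be the part of $f_V$ with frequencies $|\xi|>R$. Then $|f_V-g_V|\lesssim R^m$. Polar coordinates and the bound $\int_{|\xi|\leq r}|\hat\lambda|^2\lesssim r^{d-t_0}$ (see \cite{Mat}) give
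$$\int\|f_V\|_2^2\,dV\lesssim1,\qquad\int\|g_V\|_2^2\,dV\lesssim R^{m-t_0}.$$

For $(x,y)\in Bad_\delta$ we have $|\Pi_V(x-y)|\leq\delta$ with probability $\gtrsim\delta^m$. In that event $\Pi_V$ maps $T^\delta_{x,y}\cap[0,1]^d$ into $B(\Pi_Vx,C\delta)$. So the mean of $f_V$ on this ball is $\gtrsim\delta^{\sigma-m}$, and for small $\delta$ it is at most twice the mean of $|g_V|$. Integrating first in $y$, we get
$$\lambda\times\lambda(Bad_\delta)\lesssim\iint\delta^{-m}\int_{B(\Pi_Vx,C\delta)}|g_V|\ d\lambda(x)\,dV\lesssim\int\|g_V\|_2\|f_V\|_2\,dV\lesssim R^{\frac{m-t_0}2}.$$
This is a positive power of $\delta$. Discard $Bad_\delta$ for all dyadic $\delta\leq\delta_0(\eps)$, and let $G$ be what remains. If an $r$-cap contains $\pi^x(y)$ with $y\in G^x$, its preimage in $[0,1]^d$ lies in $T^{Cr}_{x,y}$. Hence $G$ is good.

(b) Cut $[0,1]^d$ into cubes of diameter at most $c_0/2$, and apply Theorem \ref{Ren} to the restrictions of $\lambda_n$ to each pair of cubes at distance at least $c_0$. First choose $K$ so that the sets $Bad$ have total mass at most $\eps/2$. By compactness and the assumption on $\lambda$, there is then $r_0$ for which the hypothesis on planes holds for all large $n$.
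\end{proof}

\subsection{Separating the two scales}
Fix $\sigma\in(m,t_0)$ and $\sigma'\in(d-\sigma,m)$. Below $\eps$ ranges over $1,\frac12,\frac13,\dots$. For each $Q$ and $\eps$ fix a $(\sigma',K_\eps,\eps)$-good set $G$ for $\lambda_Q$, and put
$$\theta_{Q,\eps}=\int\pi^x_*(\lambda_Q|_{G^x})\,d\lambda_Q(x).$$
This measure is $(\sigma',K_\eps)$-Frostman. If $\lambda'\in\Tan(x_0)$, then the sequence $\theta_{Q_n(x_0),\eps}$ has a limit point $\theta'_\eps$ with
\begin{equation}\label{limitpoint}
\theta'_\eps\leq\theta_{\lambda'},\qquad\|\theta_{\lambda'}-\theta'_\eps\|\leq\eps.
\end{equation}

A \emph{field} is a Borel family $(\nu_x)_{x\in F}$ of $(\sigma,K)$-Frostman measures, for some $K$, with $\supp\nu_x\subset\pi^x(F\setminus\{x\})$.

\begin{lem}\label{field}
For every field and every $\eps$, $\cB(\nu_x,\theta_{Q_n(x),\eps})\to0$ for $\mu$-a.e.\ $x$.
\end{lem}
\begin{proof}
Let $Q=Q_n(x)$. In the original coordinates, $\theta_{Q,\eps}$ is the integral of $(\sigma',K_\eps)$-Frostman measures $\nu'_{x'}$ against a measure dominated by $\mu|_Q/\mu(Q)$, and $\supp\nu'_{x'}\subset\pi^{x'}(F\setminus\{x'\})$. Since $F$ does not contain the angle $\alpha$, $\cB(\nu_{x'},\nu'_{x'})=0$. Therefore
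$$\cB(\nu_x,\theta_{Q,\eps})\leq\frac1{\mu(Q)}\int_Q|\cB(\nu_x,\nu'_{x'})-\cB(\nu_{x'},\nu'_{x'})|\,d\mu(x').$$
By Lemma \ref{MS} and compactness, $\cB$ is uniformly continuous. So the right side tends to $0$ whenever $x'\mapsto\nu_{x'}$ is approximately continuous at $x$ along dyadic cubes, which holds $\mu$-a.e.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tangent}(a)]
By Lemma \ref{good}(b), $\mu$ itself has $(\sigma,K_k,2^{-k})$-good sets $G_k$. Consider the countably many fields $\pi^x_*(\mu|_{G_k^x\cap I})$, where $I$ is a closed rational ball. For a.e.\ $x_0$, Lemma \ref{field} holds at $x_0$ for all of them and all $\eps$, and $\mu(G_k^{x_0})\to1$.

Fix $b\in(|\cos\alpha|,1)$. For an $(m+1)$-dimensional subspace $W_0$, consider the points $x\in F$ such that $|\Pi_{W_0}(y-x)|\leq b|y-x|$ for all $y\in F$. On this set $P_{W_0}$ is bi-Lipschitz, so the set has dimension at most $m-1$ and is $\mu$-null. We may assume that $x_0$ avoids these sets for a countable dense family of $W_0$.

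Suppose $\lambda'\in\Tan(x_0)$ charges an $(m+1)$-plane, parallel to a subspace $W$. By the choice of $x_0$, one of our fields has a nonzero value $\nu$ at $x_0$ whose support lies in $\{e:|\Pi_We|>|\cos\alpha|\}$. Let $\omega$ be the uniform measure on $S^{d-1}\cap W$. Under $d\omega(e')$, the variable $e\cdot e'$ has a positive continuous density on $(-|\Pi_We|,|\Pi_We|)$. Hence
\begin{equation}\label{flatpos}\cB(\nu,\omega)>0.\end{equation}

We claim $\omega\ll\theta_{\lambda'}$. For continuous even $\varphi\geq0$, and smooth $f\geq0$ supported in a fixed ball of the plane, polar coordinates and Cauchy--Schwarz give
$$\iint\frac{\varphi(\pi^x(y))}{|x-y|^m}f(x)f(y)\,dx\,dy=c\int\varphi(e)\|P_ef\|_2^2\,d\omega(e)\gtrsim\Big(\int f\Big)^2\int\varphi\,d\omega.$$
Apply this to mollifications of the restriction of $\lambda'$ to the plane. Since $t_0>m$ we may pass to the limit on the left, and the claim follows.

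By Lemma \ref{field} and \eqref{limitpoint}, the measures $\nu,\theta_{\lambda'}$ miss $\alpha$. As $\omega$ is $(m,C)$-Frostman and $\sigma+m>d$, Lemma \ref{miss} contradicts \eqref{flatpos}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tangent}(b)]
For $U$ in a countable base of the space of measures on $S^{d-1}$, put
$$A_{U,\eps}=\{x:\theta_{Q_n(x),\eps}\in U\text{ for infinitely many }n\}.$$
Almost every $x_0$ satisfies (a) and is a dyadic $\mu$-density point of each $A_{U,\eps}$ that contains it. Fix such $x_0$, measures $\lambda,\lambda'\in\Tan(x_0)$, and $\eps$. Take $\theta'_\eps$ as in \eqref{limitpoint}.

Let $Q^n$ be dyadic cubes shrinking to $x_0$ with $\lambda_{Q^n}\to\lambda$. Lemma \ref{good}(b) provides $(\sigma,K,\eps)$-good sets for $\lambda_{Q^n}$, with $K$ independent of $n$. They define fields $\nu^n_x$, which we take to be zero for $x\notin Q^n$. Along a subsequence, the integrals of these fields against $\lambda_{Q^n}$ converge to some $\theta_\eps\leq\theta_\lambda$ with $\|\theta_\lambda-\theta_\eps\|\leq\eps$.

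Given $\eta>0$, choose $U\ni\theta'_\eps$ such that $|\cB(\nu,\theta)-\cB(\nu,\theta'_\eps)|\leq\eta$ for all $(\sigma,K)$-Frostman $\nu$ and all $(\sigma',K_\eps)$-Frostman $\theta\in U$. By Lemma \ref{field}, for each $n$,
$$\cB(\nu^n_x,\theta'_\eps)\leq\eta\quad\text{for $\mu$-a.e. }x\in A_{U,\eps}.$$
Since $x_0\in A_{U,\eps}$, we have $\mu(Q^n\setminus A_{U,\eps})/\mu(Q^n)\to0$. Integrating and letting $n\to\infty$ gives $\cB(\theta_\eps,\theta'_\eps)\leq\eta$. So $\cB(\theta_\eps,\theta'_\eps)=0$.
\end{proof}

\section{Structure of the bad directions}\label{sec:bad}

\subsection{Stationary tangent measures}
Let $\Omega=(\{0,1\}^d)^{\mathbb N}$, and let $X=X(\xi)\in[0,1]^d$ be the point with binary digits $\xi\in\Omega$. Write $\xi^n$ for the first $n$ digits. For a probability measure $\tau$ on $\Omega$ and a word $v$, let $\tau^v$ be the law of the remaining digits given the cylinder $[v]$.

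A distribution $\PP$ on such measures is \emph{stationary} (a CP-chain) if
$$T(\tau,\xi)=(\tau^{\xi_1},(\xi_2,\xi_3,\dots))$$
preserves $d\tau(\xi)\,d\PP(\tau)$, and \emph{ergodic} if moreover $T$ is ergodic. Every stationary distribution is an average of ergodic ones \cite{Fur,HS}. For ergodic $\PP$, Birkhoff's theorem gives a constant $t$, the \emph{dimension} of $\PP$, with
\begin{equation}\label{exact}-\tfrac1n\log\tau[\xi^n]\to t\quad\text{almost surely and in mean.}\end{equation}

\begin{lem}\label{exist}
For $x_0$ in a set of positive $\mu$-measure there is an ergodic $\PP$ of dimension $t\geq t_0$ such that, with positive probability, $X_*\tau$ dominates a nonzero element of $\Tan(x_0)$.
\end{lem}
\begin{proof}
Put $a_n=-\log\mu(Q_n(x))-t_0n$ and $b_n=\min_{k\geq n}a_k$. Then $b_N-b_0\geq(t_1-t_0)N-C$. If \eqref{pliss} fails at $n$, then $b_{n+1}=b_n$. Otherwise $b_{n+1}-b_n\leq\log\frac{\mu(Q_n(x))}{\mu(Q_{n+1}(x))}$, and these functions are bounded in $L^2(\mu)$. By Cauchy--Schwarz, for large $N$,
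$$\int\frac1N\sum_{n<N}\|\lambda_{Q_n(x)}\|\,d\mu(x)=\frac1N\sum_{n<N}\mu\{x:\eqref{pliss}\text{ holds}\}\gtrsim1.$$
By Fatou's lemma the integrand has positive upper limit on a set of positive measure.

For $x_0$ in this set, regard $\mu^{Q_n(x_0)}$ as measures on $\Omega$. The empirical distributions of $(\mu^{Q_n(x_0)},\lambda_{Q_n(x_0)})_{n<N}$ then have a limit point under which the pair $(\tau,\lambda)$ satisfies $\lambda\leq X_*\tau$, $\lambda\in\Tan(x_0)$, and $\lambda\neq0$ with positive probability. For a.e.\ $x_0$ the law of $\tau$ is stationary. Indeed, the transition operator $f\mapsto\sum_a\tau[a]f(\tau^a)$ preserves continuity, so this follows from the law of large numbers for bounded martingale differences. Take an ergodic component for which the domination has positive probability. Its dimension is at least $t_0$ by \eqref{exact}, as $\lambda\in\cM$.
\end{proof}

For the rest of this section $\PP$ is ergodic of dimension $t$, and \emph{all entropies of random variables are conditional on $\tau$}. For a subspace $V$ put $h_n(V)=H((P_VX)_n)$. Conditioning on $\xi^n$ and using stationarity gives $h_{n+k}\geq h_n+h_k-C$, with $C=C(d)$. Hence
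\begin{equation}\label{Ddef}
D(V):=\lim_n\frac{h_n(V)}n=\sup_n\frac{h_n(V)-C}n.
\end{equation}
Moving $V$ by $2^{-n}$ changes $h_n(V)$ by $O(1)$, so $D$ is lower semicontinuous. Also $D(\{0\})=t$.

\subsection{Estimate of tubes}
The next lemma is a uniform version of the local entropy averages of \cite{HS}.

\begin{lem}\label{tubes}
Let $0<\sigma<D(V)$. There are a neighborhood $\mathcal U$ of $V$ and an almost surely finite function $M(\tau,\xi)$ such that for all $V'\in\mathcal U$, $a\in\R^d$, $r>0$ and $K\geq1$,
$$\tau\{\xi:M(\tau,\xi)\leq K,\ |P_{V'}(X-a)|\leq r\}\lesssim Kr^\sigma.$$
\end{lem}
\begin{proof}
With a large constant $C_1=C_1(d)$, put
$$f(\tau,\xi)=-\log\tau\{\xi':|P_V(X(\xi')-X(\xi))|\leq C_12^{-p}\}.$$
Then $\E f=h_p(V)+O(1)$, and we fix $p$ with $\E f>p\sigma$. By Birkhoff's theorem there is an almost surely finite $M$ such that, for every $n$, some $u\in\{0,\dots,p-1\}$ satisfies
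\begin{equation}\label{birk}\sum_{i<n}f\circ T^{u+ip}\geq np\sigma-\log M.\end{equation}
Let $\|P_{V'}-P_V\|<2^{-p}$ and $A=\{x:|P_{V'}(x-a)|\leq2^{-(n+1)p}\}$. For a word $v$, let $s(v)$ be the $\tau^v$-probability that the next $p$ digits lead to a closed cube meeting $A$. Induction on the number of factors shows that, for each $u$,
$$\int_{X\in A}\ \prod_{i<n}s(\xi^{u+ip})^{-1}\,d\tau(\xi)\leq1.$$
If $X\in A$, then $s(\xi^{u+ip})\leq2^{-f\circ T^{u+ip}}$ by the choice of $C_1$. So \eqref{birk} gives $\tau\{M\leq K,\,X\in A\}\leq pK2^{-np\sigma}$.
\end{proof}

\begin{lem}\label{tail}
Let $\cG$ be a finite-valued function of $\xi$ that takes at most $C$ values on each cylinder of length $p$. Let $A$ be the entropy of $(P_VX)_{p+l}$ given the observed values of $\tau$ and $\cG$. Then $\E(lD(V)-A)_+=o(l)$ as $l\to\infty$, uniformly in $p$ and $\cG$.
\end{lem}
\begin{proof}
We may assume $D(V)>0$. Take $\sigma,M$ as in Lemma \ref{tubes}, and let $G=\{M\circ T^p\leq K\}$. Fix $\tau$. For a value $g$ of $\cG$, let $a(g)=\tau(G\cap\{\cG=g\})$, and let $b(g)\geq a(g)$ be the total mass of the cylinders of length $p$ on which $g$ occurs. Then $\sum_gb(g)\leq C$. Given $G$ and $\cG=g$, each value of $(P_VX)_{p+l}$ has probability $\lesssim K2^{-l\sigma}b(g)/a(g)$. By concavity of entropy,
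$$A\geq\tau(G\mid\cG=g)\Big(l\sigma-\log\frac{Kb(g)}{a(g)}-O(1)\Big).$$
Since $a\log(b/a)\lesssim b$, we get $\E(l\sigma-A)_+\leq l\sigma\operatorname{Prob}(M>K)+O(1+\log K)$. Now take $K$ large and $\sigma$ close to $D(V)$.
\end{proof}

\subsection{Countably many subspaces}
Put $r(V)=\dim V+D(V)$. This function is nondecreasing in $V$, since a scalar coordinate has entropy at most $n+O(1)$ at scale $2^{-n}$. Submodularity of entropy gives
$$r(V+V')+r(V\cap V')\leq r(V)+r(V').$$
So for each $e\in S^{d-1}$ there is a largest subspace $V(e)\ni e$ with $r(V(e))=r(e)$. The same two properties show that
\begin{equation}\label{nested}
e'\in V(e)\cap S^{d-1}\ \Longrightarrow\ D(e')\leq D(e)\ \text{ and }\ V(e')\subset V(e).
\end{equation}

\begin{lem}\label{jump}
Let $D(e)<t$. Suppose that unit vectors $e_k\neq e$ tend to $e$, and that $\frac{e_k-e}{|e_k-e|}$ tends to a vector outside $V(e)$. Then $\liminf D(e_k)>D(e)$.
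\end{lem}
\begin{proof}
The vector $e_k$ is parallel to $e-2^{-n}w_k$, where $n=n_k\to\infty$, $w_k\perp e$ and $1\leq|w_k|\leq2$. Passing to a subsequence that realizes the lower limit, we may assume $w_k\to w\notin V(e)$. Put $V=\operatorname{span}(e,w)$ and
$$b=\tfrac12(t-D(e))>0,\qquad c=1-D(e)+D(V)=r(V)-r(e)>0.$$
Write $X=Y+Re$ with $Y\in e^\perp\cong\R^{d-1}$, and put $Z=Y+2^{-n}Rw_k$. The map $X\mapsto Z$ has kernel $\R e_k$, so by \eqref{Ddef}
\begin{equation}\label{upperZ}H(Z_{2n})\leq2nD(e_k)+O(1).\end{equation}

\emph{Step 1: reduction to a convolution.} We have $H(Y_{2n}\mid Y_n)=nD(e)+o(n)$, while conditioning on $\xi^n$ gives $H(Y_{2n}\mid Y_n,R_n)\geq nD(e)-o(n)$. So the mutual information satisfies
$$I(Y_{2n};R_n\mid Y_n)=o(n).$$
As $H(R_n\mid Y_n)=2bn+o(n)$, also $H(R_n\mid Y_{2n})=2bn+o(n)$.

Fix a large $q$, and let $i$ run over the multiples of $q$ in $[0,n-q]$. Put $\mathcal F_i=(Y_{n+i},R_i)$. By the chain rule,
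\begin{equation}\label{three}
\begin{aligned}
\sum_iI(Y_{n+i+q};R_{i+q}\mid\mathcal F_i)&\leq I(Y_{2n};R_n\mid Y_n)=o(n),\\
\sum_iH(Y_{n+i+q}\mid\mathcal F_i)&\geq H(Y_{2n}\mid Y_n,R_n)-O(q)\geq nD(e)-o(n),\\
\sum_iH(R_{i+q}\mid\mathcal F_i)&\geq H(R_n\mid Y_{2n})-O(q)\geq2bn-o(n).
\end{aligned}
\end{equation}
Choose $i$ uniformly at random. Given $i,\tau,\mathcal F_i$, let $Y',R'$ be the rescaled positions of $Y,R$ in their cubes, and let $\rho,\kappa$ be their laws. Then $2^{n+i}Z$ is a translate of $Y'+R'w_k$, and as $k\to\infty$,
\begin{equation}\label{rhokappa}
\E H_q(\rho)\geq qD(e)-o(1),\qquad\E H_q(\kappa)\geq2bq-o(1).
\end{equation}
By the first line of \eqref{three} and Pinsker's inequality, the joint law of $(Y'_q,R'_q)$ is on average within $o(1)$ of the product law in total variation. This pair takes $2^{dq}$ values, and $|w_k-w|\leq2^{-q}$ for large $k$. Moreover $\mathcal F_i$ determines $Z_{n+i}$ up to $O(1)$ choices. Therefore
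\begin{equation}\label{lowerZ}
\begin{aligned}
H(Z_{2n})&\geq H(Z_n)+\sum_i\big(H(Z_{n+i+q}\mid\mathcal F_i)-C\big)\\
&\geq nD(e)+\frac nq\big(\E H_q(\rho*\kappa_w)-C'\big)-o(n),
\end{aligned}
\end{equation}
where $C'$ does not depend on $q$.

\emph{Step 2: verification of \eqref{unsat}.} The component $\rho^{(j)}$ is the rescaled law of $Y$ given $\tau$ and $\cG=(Y_p,R_i)$, where $p=n+i+j$. Since $P_wY=P_VX$, Lemma \ref{tail} gives
$$\E\big(lD(V)-H_l(P_w\rho^{(j)})\big)_+=o(l),\qquad\E\big(lD(e)-H_l(\rho^{(j)})\big)_+=o(l),$$
uniformly in $k,q,j$. On the other hand, $\frac1q\sum_{j<q}\E H_l(\rho^{(j)})$ is at most the average of $H(Y_{p+l}\mid Y_p)$ over $n\leq p<n+q\lfloor n/q\rfloor$. This average telescopes, and tends to $lD(e)$ as $k\to\infty$. Hence also
$$\limsup_k\frac1q\sum_{j<q}\E\big(H_l(\rho^{(j)})-lD(e)\big)_+=o(l),$$
uniformly in $q$. As $D(e)-D(V)=1-c$, we can fix a large $l$ so that, for every $q$, \eqref{unsat} holds for all large $k$.

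Lemma \ref{growth} now applies, with $\eta$ independent of $q$. Together with \eqref{upperZ}, \eqref{rhokappa} and \eqref{lowerZ} it gives
$$2\liminf_kD(e_k)\geq2D(e)+\eta-C'/q.$$
Taking $q$ large completes the proof.
\end{proof}

\begin{prop}\label{structure}
There are only countably many subspaces $V(e)$ with $D(e)<t$.
\end{prop}
\begin{proof}
Let $\Sigma_j=\{e:D(e)<t,\ \dim V(e)\leq j+1\}$. For $e\in\Sigma_j$ choose, from a countable dense family, a $j$-dimensional subspace $W$ such that $|\Pi_Ww|>1/2$ for all unit vectors $w\in V(e)\cap e^\perp$. By Lemma \ref{jump} and compactness there is an integer $k$ such that
$$|e'-e|\leq\tfrac1k,\quad D(e')\leq D(e)+\tfrac1k\quad\Longrightarrow\quad|\Pi_W(e'-e)|\geq\tfrac12|e'-e|.$$
Split $\Sigma_j$ into countably many pieces, on each of which $W,k$ are constant and both $e$ and $D(e)$ vary by at most $1/k$. On each piece $\Pi_W$ is bi-Lipschitz. So $\Sigma_j$ has $\sigma$-finite $\mathcal H^j$ measure.

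If $D(e)<t$ and $\dim V(e)=j+1$, then $V(e)\cap S^{d-1}\subset\Sigma_j$ by \eqref{nested}. These spheres have positive $\mathcal H^j$ measure, and distinct ones meet in an $\mathcal H^j$-null set. So there are countably many of them.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{Two lemmas on slices}
The first lemma is a form of Furstenberg's dimension conservation \cite{Fur}. We recall the argument.

\begin{lem}\label{fibres}
Let $\PP$ be ergodic of dimension $t$, and let $L:\R^{2d}\to\R^d$ be linear. For $\PP\times\PP$-a.e.\ $(\tau,\tau')$, almost all conditional measures of $X_*\tau\times X_*\tau'$ on the fibers of $L$ vanish on sets of dimension less than $2t-d$.
\end{lem}
\begin{proof}
The law of $\tau\times\tau'$ is a stationary distribution for $\R^{2d}$, and by \eqref{exact} almost all of its ergodic components have dimension $2t$. Fix such a component, and use the notation $\tau,\xi,X,T$ for it. Let $\tau_{LX}$ be the conditional measure given $LX$, and $f=-\log\tau_{LX}[\xi_1]$. Then $-\log\tau_{LX}[\xi^n]=\sum_{j<n}f\circ T^j$, so the conditional measures have local dimension $\E f$ almost everywhere. Moreover
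$$2tn=H(\xi^n)\leq dn+O(1)+\sum_{j<n}H(\xi_{j+1}\mid\xi^j,(LX)_n).$$
By stationarity, the $j$-th term is the entropy of $\xi_1$ given the cell of $LX$ in a translated grid of mesh $2^{j-n}$. Conditional expectations along any sequence of grids with mesh tending to $0$ converge in $L^1$. So this term tends to $\E f$ as $n-j\to\infty$, and $\E f\geq2t-d$.
\end{proof}

Since $d$ is even, there is an orthogonal matrix $J_0$ with $J_0^2=-I$. Let $J$ be its conjugate by a Haar random element of $O(d)$, and put
$$g=(\cos\alpha)I+(\sin\alpha)J.$$
Then $g$ is a rotation, and $g^{-1}$ has the same law as $g$. For each unit vector $v$, the point $gv$ is uniformly distributed on the $(d-2)$-sphere $\{e\in S^{d-1}:e\cdot v=\cos\alpha\}$.

\begin{lem}\label{slices}
Let $A\subset\R^d$ be compact with upper box dimension at most $t$, where $t\geq m$, and let $V$ be an $m$-dimensional subspace. Then $\dH(A\cap g^{-1}V)\leq t-m$ almost surely.
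\end{lem}
\begin{proof}
Write $\bar v=v/|v|$. If $gv\in V$, then $|\Pi_V\bar v|\geq|\cos\alpha|$. By countable stability it suffices to treat a part $A'$ of $A$ on which $|v|\geq c>0$ and one of the following holds throughout:
$$|\Pi_V\bar v|=|\cos\alpha|,\qquad\text{or}\qquad|\Pi_V\bar v|\geq|\cos\alpha|+c.$$
Let $v\in A'$, and suppose $B(v,\delta)$ meets $A'\cap g^{-1}V$. In the first case $g\bar v$ is within $O(\delta)$ of $\pm\Pi_V\bar v/\cos\alpha$. In the second it is within $O(\delta)$ of the band $\{e\in S^{d-1}\cap V:|e\cdot\bar v-\cos\alpha|\lesssim\delta\}$, which is covered by $O(\delta^{2-m})$ balls of radius $\delta$. In both cases the probability is $\lesssim\delta^{d-2}\delta^{2-m}=\delta^m$. So the expected $\delta$-covering number of $A'\cap g^{-1}V$ is $\lesssim_\eps\delta^{m-t-\eps}$ for every $\eps>0$. Apply Fatou's lemma.
\end{proof}

\subsection{Choice of the measures}
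Fix $x_0$ satisfying Proposition \ref{tangent} and Lemma \ref{exist}, with the corresponding $\PP$ and $t>m$. The set of \emph{bad directions}
$$\Sigma=\{e\in S^{d-1}:D(e)\leq m\}$$
is closed. We claim that $\dim V(e)\leq m$ for $e\in\Sigma$. Otherwise there is an $(m+1)$-dimensional $V$ with $e\in V\subset V(e)$, and $D(V)=D(e)-m\leq0$. By \eqref{Ddef}, $h_n(V)$ is then bounded, so $P_VX_*\tau$ is almost surely purely atomic. Thus a nonzero element of $\Tan(x_0)$ charges an $(m+1)$-plane, against Proposition \ref{tangent}(a). By Proposition \ref{structure},
\begin{equation}\label{cover}
\Sigma\text{ is covered by countably many $m$-dimensional subspaces.}
\end{equation}

Let $S=ag$, with $a$ uniform in $[1,2]$ and independent of $g$, and put $L_S(y,z)=y-Sz$. Let $U_1\subset U_2\subset\cdots$ be open subsets of $S^{d-1}$, with closures disjoint from $\Sigma$ and with union $S^{d-1}\setminus\Sigma$. Each $\overline{U_i}$ is covered by finitely many neighborhoods from Lemma \ref{tubes}, with a common exponent $\sigma_i\in(m,m+1)$.

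By Fubini's theorem we can choose $\tau,\tau'$ so that:
\begin{itemize}
\item $X_*\tau$ and $X_*\tau'$ dominate nonzero measures $\lambda,\lambda'\in\Tan(x_0)$;
\item the conclusion of Lemma \ref{fibres} holds for $L_S$ for a.e.\ $S$;
\item almost everywhere with respect to $\tau$ and to $\tau'$, the convergence \eqref{exact} holds and the countably many functions $M$ just chosen are finite.
\end{itemize}
Restrict $\tau$ to a set of positive measure on which $\frac{d\lambda}{dX_*\tau}(X)>0$, the convergence \eqref{exact} is uniform, and each of the functions $M$ is bounded. Let $\lambda_1$ be the image of this restriction under $X$, and define $\lambda_2$ from $\tau'$ in the same way.

Then $\lambda_1\ll\lambda$, $\lambda_2\ll\lambda'$, and both supports have upper box dimension at most $t$. Every $r$-tube with direction in $U_i$ has $\lambda_1$- and $\lambda_2$-measure $\lesssim_ir^{\sigma_i}$. Hence $\theta_{\lambda_1}|_{U_i}$ and $\theta_{\lambda_2}|_{U_i}$ are $(\sigma_i,C_i)$-Frostman. Proposition \ref{tangent}(b) and Lemma \ref{miss} give
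\begin{equation}\label{zero}
\cB(\theta_{\lambda_1}|_{U_i},\theta_{\lambda_2}|_{U_i})=0\quad\text{for all }i.
\end{equation}

\subsection{Good pairs form the angle $\alpha$}
Put $\Lambda=\lambda_1\times\lambda_2$, and let $\Lambda_{S,p}$ be its conditional measure on $L_S^{-1}(p)$. For two points $(y,z),(y',z')$ write $u=y'-y$ and $v=z'-z$. They lie on the same fiber exactly when $u=Sv$. Let $O_i$ be the open set of pairs of points with $|u|,|v|>1/i$ and $\bar u,\bar v\in U_i$.

Fix $(y,z)$. Apply Lemma \ref{slices} to $\supp\lambda_2-z$ with $g$, and to $\supp\lambda_1-y$ with $g^{-1}$, for each subspace in \eqref{cover}. For a.e.\ $S$ we find that the points $(y',z')\in\supp\Lambda$ on the fiber through $(y,z)$ for which $u=0$, $\bar u\in\Sigma$ or $\bar v\in\Sigma$ form a set of dimension at most
$$t-m<2(t-m)=2t-d.$$
The measures $\Lambda_{S,p}$ are absolutely continuous with respect to those in Lemma \ref{fibres}, so they vanish on such sets. By Fubini's theorem, for a.e.\ $S$ and $L_S\Lambda$-a.e.\ $p$, the measure $\Lambda_{S,p}\times\Lambda_{S,p}$ is carried by $\bigcup_iO_i$. Fix $i$ such that
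\begin{equation}\label{positive}
\int\big(\Lambda_{S,p}\times\Lambda_{S,p}(O_i)\big)^{1/2}\,dL_S\Lambda(p)>0
\end{equation}
for a set of $S$ of positive probability.

Fix such an $S$, and let $\delta=2^{-n}$. For a dyadic $\delta$-cube $Q\subset\R^d$, let $\Lambda_Q$ be $\Lambda$ conditioned on $L_S^{-1}Q$. Only $O(\delta^{-d})$ cubes occur, so by Cauchy--Schwarz
\begin{align*}
\delta^{-d}\,\Lambda\times\Lambda\big(O_i\cap\{|u-Sv|\leq\sqrt d\,\delta\}\big)&\geq\delta^{-d}\sum_QL_S\Lambda(Q)^2\,\Lambda_Q\times\Lambda_Q(O_i)\\
&\gtrsim\Big(\sum_QL_S\Lambda(Q)\big(\Lambda_Q\times\Lambda_Q(O_i)\big)^{1/2}\Big)^2.
\end{align*}
By martingale convergence $\Lambda_{Q_n(p)}\to\Lambda_{S,p}$ for a.e.\ $p$. Since $O_i$ is open, Fatou's lemma and \eqref{positive} show that the last expression has positive lower limit.

Finally we integrate in $S$. For $1/i<|u|,|v|\leq\sqrt d$, the event $|u-Sv|\leq\sqrt d\,\delta$ confines $a$ to an interval and $g\bar v$ to a cap, both of size $O_i(\delta)$. So it has probability $\lesssim_i\delta^{d-1}$, and it is empty unless $|\bar u\cdot\bar v-\cos\alpha|\leq C_i\delta$. Another application of Fatou's lemma yields
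$$\liminf_{n\to\infty}\ \delta^{-1}\,\theta_{\lambda_1}\times\theta_{\lambda_2}\{(e,e')\in U_i\times U_i:|e\cdot e'-\cos\alpha|\leq C_i\delta\}>0.$$
This contradicts \eqref{zero}, and Theorem \ref{main} is proved.

\section{Discussion}

The parity of $d$ enters twice. First, a linear map in odd dimension has a real eigenvector, so it cannot turn every vector by $\alpha$. Second, the exponent in Lemma \ref{good}(a) is uniform only up to the integer part of the dimension, as measures on a plane show. When $d$ is even and $\dH E>d/2$, this exponent and the one from Ren's theorem add up to more than $d$, as Lemma \ref{MS} requires. When $d$ is odd and $\dH E$ is close to $d/2$ they do not. Proposition \ref{structure} holds in every dimension, so these are the two points to address for Conjecture \ref{conj}.

For a single angle $\alpha\neq\pi/2$, the constructions in \cite{Mathe,Fra} stay well below $d/2$, and $C(d,\alpha)$ may be smaller than $d/2$ for large $d$. Our argument cannot show this, because both Lemma \ref{MS} and the inequality $t-m<2t-d$ require dimension greater than $d/2$.

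\begin{thebibliography}{99}
\bibitem{CPZ} A. Cohen, C. Pohoata and D. Zakharov, Lower bounds for incidences, \emph{Invent. Math.} 240 (2025).
\bibitem{CSWZ} A. Cohen, P. Shmerkin, H. Wang and D. Zakharov, Spread-out Furstenberg sets II: general configurations and fractal restricted projections, arXiv:2610.13682.
\bibitem{DGO} D. D\k{a}browski, M. Goering and T. Orponen, On the dimension of $s$-Nikod\'ym sets, arXiv:2407.00306.
\bibitem{Fra} R. Fraser, A framework for constructing sets without configurations, arXiv:1810.01219.
\bibitem{Fur} H. Furstenberg, Ergodic fractal measures and dimension conservation, \emph{Ergodic Theory Dynam. Systems} 28 (2008).
\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, On Falconer's distance set problem in the plane, \emph{Invent. Math.} 219 (2020).
\bibitem{Har} V. Harangi, Large dimensional sets not containing a given angle, \emph{Cent. Eur. J. Math.} 9 (2011).
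\bibitem{HK} V. Harangi, T. Keleti, G. Kiss, P. Maga, A. M\'ath\'e, P. Mattila and B. Strenner, How large dimension guarantees a given angle?, \emph{Monatsh. Math.} 171 (2013).
\bibitem{Hoc} M. Hochman, On self-similar sets with overlaps and inverse theorems for entropy, \emph{Ann. of Math.} 180 (2014).
\bibitem{HS} M. Hochman and P. Shmerkin, Local entropy averages and projections of fractal measures, \emph{Ann. of Math.} 175 (2012).
\bibitem{IMP} A. Iosevich, M. Mourgoglou and E. Palsson, On angles determined by fractal subsets of the Euclidean space, \emph{Math. Res. Lett.} 23 (2016).
\bibitem{IP} A. Iosevich and E. Palsson, An improved dimensional threshold for the angle problem, arXiv:1807.05465.
\bibitem{KV} V. Kaimanovich and A. Vershik, Random walks on discrete groups: boundary and entropy, \emph{Ann. Probab.} 11 (1983).
\bibitem{Liu} B. Liu, On Hausdorff dimension of radial projections, \emph{Rev. Mat. Iberoam.} 37 (2021).
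\bibitem{Mathe} A. M\'ath\'e, Sets of large dimension not containing polynomial configurations, \emph{Adv. Math.} 316 (2017).
\bibitem{Mat} P. Mattila, \emph{Fourier Analysis and Hausdorff Dimension}, Cambridge University Press, 2015.
\bibitem{MS} P. Mattila and P. Sj\"olin, Regularity of distance measures and sets, \emph{Math. Nachr.} 204 (1999).
\bibitem{Orp} T. Orponen, On the projections of Ahlfors regular sets in the plane, preprint, 2024.
\bibitem{OSW} T. Orponen, P. Shmerkin and H. Wang, Kaufman and Falconer estimates for radial projections and a continuum version of Beck's theorem, \emph{Geom. Funct. Anal.} 34 (2024).
\bibitem{Ren} K. Ren, Discretized radial projections in $\R^d$, arXiv:2309.04097.
\bibitem{Sze} G. Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed., American Mathematical Society, 1975.
\bibitem{Wu} M. Wu, Projection theorems with countably many exceptions and applications to the exact overlaps conjecture, preprint, 2025.
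\end{thebibliography}

\end{document}
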